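\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{\textbf{Generators, index and invariant subspaces in $\Po^t(\mu)$-spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many functions are needed to generate a shift invariant subspace. In the standard weighted Bergman spaces $A^t_\alpha$, for all $t>0$, $\alpha>-1$ and $n\geq1$, a subspace of index $n$ has $n$ generators, with norm bounds independent of the subspace. This gives a Beurling-type theorem in the range where the wandering subspace theorem is unavailable or false. In an arbitrary $\Po^t(\mu)$-space of analytic functions on the disk with $t\geq1$, and for every pure subnormal operator with essential spectrum in the circle, we show that $n+1$ generators suffice. This bound is sharp.
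\end{abstract}

\section{Introduction}

Let $\mu$ be a finite positive Borel measure on the closed unit disk, and let $\Po^t(\mu)$ be the closure of the analytic polynomials in $L^t(\mu)$. We call $\Po^t(\mu)$ a \textit{space of analytic functions} if the evaluations at points of $\D$ are locally uniformly bounded, and each element is determined by the analytic function which it induces on $\D$. Normalized arc length $m$ on $\T$ gives the Hardy spaces. If $dA$ is normalized area measure, then $(1-|z|^2)^\alpha dA$ gives the Bergman spaces $A^t_\alpha$. Limani and Malman \cite{LM} studied a class of spaces between these two, and the subspaces invariant for the shift $f\mapsto zf$ which are generated there by inner functions. For the measures $(1-|z|)^\alpha dA+\omega\,dm$, their description was completed by Malman \cite{Ma}.

These results concern subspaces generated by one bounded function. By Beurling's theorem, a Hardy space has no others. Our question is what remains of this for an \textit{arbitrary} closed invariant subspace $M$ of $\Po^t(\mu)$. Write $[f_1,f_2,\ldots]$ for the invariant subspace generated by the listed functions, and $\rank M$ for the least number of generators of $M$. Generators must span $M/zM$, so
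\[
\rank M\geq \ind M:=\dim M/zM.
\]
Is the index the only obstruction?

In the Bergman spaces every index occurs \cite{ABFP,HRS}. Aleman, Richter and Sundberg \cite{ARS96} proved that each invariant subspace of $A^2_0$ is generated by its wandering subspace $M\ominus zM$, so that rank and index agree. Shimorin \cite{S1,S2} extended this to $A^2_\alpha$ for $-1<\alpha\leq1$. This approach cannot go further: the wandering subspace theorem fails for $\alpha>4$ by work of Hedenmalm and Zhu \cite{HZ}, and for every $\alpha>1$ by recent work of Lin, Xu and Yu \cite{LXY}. For $t\neq2$, it is shown in \cite{ARS96} that a subspace of $A^t_0$ already known to be singly generated is generated by its extremal function. For $t\neq2$ or $\alpha>1$, we know of no earlier proof that subspaces of finite index $n\geq2$ are finitely generated at all.

Our main theorem answers the question for all exponents and indices, and for all weights $\rho$ of the following kind. Here $\varphi_a(z)=(a-z)/(1-\bar az)$ and $d(a,z)=|\varphi_a(z)|$.

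\begin{enumerate}
\item[(R)] The weight $\rho$ is positive, integrable on $\D$, and \textit{slowly varying}: there is a constant $C$ such that $\rho(z)\leq C\rho(w)$ whenever $d(z,w)\leq1/2$.
\end{enumerate}
The standard weights satisfy (R), but $\rho$ need not be radial. Vector-valued functions cause no extra work, so we let $A^t_\rho(\ell^2)$ denote the space of analytic functions in $L^t(\rho\,dA,\ell^2)$. It contains $\Po^t(\rho\,dA)$ as an invariant subspace.

\begin{thm}\label{main}
Let $0<t<\infty$ and let $\rho$ satisfy (R). Every invariant subspace $M$ of $\Po^t(\rho\,dA)$, or more generally of $A^t_\rho(\ell^2)$, satisfies
\[
\rank M=\ind M.
\]
More precisely, if $g_1,\ldots,g_n$ is a basis of $M$ modulo $zM$, then there exist $F_j\in g_j+zM$ such that
\[
M=[F_1,\ldots,F_n],\qquad \sum_j\|F_j\|\leq C\sum_j\|g_j\|,
\]
where $C$ depends only on $n$, $t$ and $\rho$.
\end{thm}

For $t=2$ this says that the wandering subspace, although it need not generate $M$, can be tilted by a bounded amount to a subspace which does.

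Without any regularity of the measure, at most one more generator is needed.

\begin{thm}\label{general}
Let $1\leq t<\infty$ and let $\Po^t(\mu)$ be a space of analytic functions. Then every invariant subspace $M$ satisfies
\[
\ind M\leq\rank M\leq\ind M+1.
\]
The same holds for $0<t<1$ if $\mu(\T)=0$.
\end{thm}

The proof applies also to subnormal operators with no cyclic vector. Recall that such an operator is \textit{pure} if it has no normal direct summand. Its \textit{multiplicity} is the least number of vectors whose orbits span a dense subspace.

\begin{thm}\label{subnormal}
Let $S$ be a pure subnormal operator on a separable Hilbert space, with essential spectrum contained in $\T$, and let $n=\dim\ker S^*$. Then the multiplicity of $S$ is $n$ or $n+1$. Both values occur for every $n\geq1$.
\end{thm}

We return to measures with mass on the circle. A space of analytic functions is irreducible in the sense of \cite{ARS09}. It is proved there that if $t\geq1$ and $\mu(\T)>0$, then all its non-zero invariant subspaces have index one. This leads to the following consequence, whose first statement covers all the spaces of \cite{LM} with $t\geq 1$ and $\mu(\T)>0$.

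\begin{cor}\label{boundary}
Let $1\leq t<\infty$, and let $\Po^t(\mu)$ be a space of analytic functions with $\mu(\T)>0$. Then every invariant subspace is generated by two functions, and in general two are needed. If $\mu|\D=\rho\,dA$ with $\rho$ satisfying (R), then one function suffices.
\end{cor}

The proofs have two parts. First, $n$ random elements of $M$ almost surely generate it, except for a discrete set of points where they become dependent modulo $(z-a)M$. This may be compared with Frostman's theorem on shifts of inner functions. Second, the exceptional points are divided out. For one function the tool is Horowitz's product \cite{Ho}. For $n\geq2$ the factors are non-commuting matrices, and this is where the difficulty of Theorem \ref{main} lies. The smallness of a determinant near a cluster of its zeros no longer compensates for the division, and it is not clear that the quotient generates the original functions. We resolve the first problem by a fixed point argument which bounds the curvature of the random ensemble, and the second by the order in which the zeros are removed.

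Section \ref{coordsec} sets up coordinates on $M$, and Section \ref{randomsec} proves the bound $n+1$. Sections \ref{curvsec} and \ref{divsec} contain the proof of Theorem \ref{main}. The examples showing sharpness are in Section \ref{examplesec}.

\section{Assumptions (F), (N), and coordinates on invariant subspaces}\label{coordsec}

Our spaces are separable, so there is nothing to prove when the index is infinite. We treat the remaining cases together. Let $M\neq\{0\}$ be a closed subspace of $L^t(\mu,\ell^2)$ with $zM\subset M$, where $\mu(\T)=0$ if $t<1$. We write $\|f\|=(\int|f|^td\mu)^{1/t}$ for every $t>0$, and assume the following.

\begin{enumerate}
\item[(F)] Multiplication by $z-\lambda$ is bounded below on $M$ for each $\lambda\in\D$, and $n=\ind M$ satisfies $1\leq n<\infty$.
\item[(N)] If $x\in L^t(\mu|\T,\ell^2)$ and $L^\infty(\mu)x\subset M$, then $x=0$.
\end{enumerate}

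In a space of analytic functions, the lower bound in (F) follows from the maximum principle on a small disk around $\lambda$. Moreover $\bigcap_jz^jM=\{0\}$, which gives $n\geq1$ and (N).

The operator $S$ of Theorem \ref{subnormal} has no eigenvalues. So $S-\lambda$ is bounded below for $|\lambda|<1$ and invertible for $|\lambda|>1$. The spectral theorem for its minimal normal extension then represents $S$ as the shift on a space $M$ as above, with $t=2$. Purity gives (N). It also gives $n\geq1$, since otherwise the spectrum would lie in $\T$ and $S$ would be unitary.

Let $E\subset\T$ be closed with $m(E)=0$, and let $f\in M$. Powers of a peak function for $E$ show that $1_Ef\in M$. Polynomials are dense in $C(E)$, so (N) gives $1_Ef=0$. We may therefore assume that $\mu|\T=\omega\,dm$. Dominated convergence now shows that $M$, and each of its invariant subspaces, is invariant under $H^\infty$.

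The quotients $M/(z-\lambda)M$ form a holomorphic vector bundle, as in Cowen--Douglas theory \cite{CD}. We use it in the following form.

\begin{lemma}\label{coord}
There is a continuous linear map $f\mapsto\wt f$ from $M$ to the space of $\C^n$-valued analytic functions on $\D$ such that:
\begin{enumerate}
\item[(i)] for $\lambda\in\D$, the map $f\mapsto\wt f(\lambda)$ is onto $\C^n$ and has kernel $(z-\lambda)M$;
\item[(ii)] $\wt{hf}=h\wt f$ for $h\in H^\infty$;
\item[(iii)] there are linear maps $e(z):\C^n\to\ell^2$ such that each $f\in M$ satisfies $f(z)=e(z)\wt f(z)$ for $\mu$-almost every $z\in\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V\subset M$ be finite-dimensional with $V\cap(z-\lambda_0)M=\{0\}$. The map $(v,g)\mapsto v+(z-\lambda)g$ is bounded below on $V\oplus M$ for $\lambda$ near $\lambda_0$. So the codimension of $(z-\lambda)M$ is lower semicontinuous.

If $V$ is a complement of $(z-\lambda_0)M$, write $f=\pi f+(z-\lambda_0)Rf$ with bounded maps $\pi:M\to V$ and $R:M\to M$. For $|\lambda-\lambda_0|<1/\|R\|$ set
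\[
\pi_\lambda=\pi\big(I-(\lambda-\lambda_0)R\big)^{-1}=\sum_{j\geq0}(\lambda-\lambda_0)^j\pi R^j.
\]
The identity $g-(\lambda-\lambda_0)Rg=\pi g+(z-\lambda)Rg$ shows that $\pi_\lambda$ is a projection onto $V$ with kernel $(z-\lambda)M$. Thus the codimension is locally constant where it is finite, and so equals $n$ throughout $\D$. The maps $\pi_\lambda$ give local coordinates with analytic transition matrices. Every holomorphic vector bundle on $\D$ is trivial \cite[Theorem 30.4]{Fo}, and we obtain (i).

Part (ii) holds because $(h-h(\lambda))f\in(z-\lambda)M$. Finally,
\[
f=\sum_{j<J}(z-\lambda_0)^j\pi R^jf+(z-\lambda_0)^JR^Jf,
\]
and the last term tends to zero in $L^t$ on a small disk around $\lambda_0$. Hence $f(z)=(\pi_zf)(z)$ almost everywhere on that disk, which gives (iii).
\end{proof}

We regard a tuple $K=(k_1,\ldots,k_n)\in M^n$ as a row, and put $|K|^2=\sum|k_j|^2$ and $\|K\|=\|\,|K|\,\|$. Let $\wt K$ be the square matrix with columns $\wt k_j$. Suppose that $\det\wt K$ has only simple zeros. At each zero $a$, the kernel of $\wt K(a)$ is spanned by a unit vector $v_a$, and
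\[
k_a^*:=\frac{Kv_a}{z-a}\in M.
\]
We denote by $[K]_*$ the invariant subspace generated by the $k_j$ and all the $k_a^*$.

\begin{lemma}\label{division}
Let $K$ be as above, and let $F\in M^n$ be such that $\det\wt F$ has no zeros and $[K]\subset[F]$. Then $[K]_*\subset[F]$.
\end{lemma}

\begin{proof}
The space $F\C^n+(z-a)[F]$ is closed and dense in $[F]$. So $Kv_a=Fc+(z-a)h$ with $c\in\C^n$ and $h\in[F]$. Taking coordinates at $a$ gives $c=0$, and thus $k_a^*=h$.
\end{proof}

\section{Cauchy transforms and random generators}\label{randomsec}

We first prove a criterion for membership in $[K]_*$. As in \cite{ARS09}, the tool is the Cauchy transform of an annihilating measure. The uniqueness statement we need is a known consequence of Aleksandrov's work \cite{Al}. We include a short proof.

\begin{lemma}\label{unique}
Let $G,H\in H^{1/2}$ satisfy $H=\overline G$ almost everywhere on $\T$, and let $m(|G|>s)=o(1/s)$ as $s\to\infty$. Then $G$ is constant.
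\end{lemma}

\begin{proof}
Let $R$ be $H+G$ or $i(H-G)$. On $\T$ it is real and $|R|\leq2|G|$. Hence, as $y\to\infty$,
\[
\int_\T\log(1+R^2/y^2)\,dm=\int_0^\infty\frac{2s\,m(|R|>s)}{y^2+s^2}\,ds=o(1/y).
\]
Since $1\pm iR/y\in H^{1/2}$, the Poisson majorization gives $\log|1\pm iR(\lambda)/y|\leq o(1/y)$ for each $\lambda\in\D$. So $R(\lambda)$ is real, and $R$ is constant.
\end{proof}

For a complex measure $\sigma$ on the closed disk with $\sigma|\T\ll m$, put
\begin{gather*}
C\sigma(\lambda)=\int\frac{d\sigma(z)}{z-\lambda},\qquad G\sigma(\lambda)=\lambda\int\frac{d\overline\sigma(z)}{1-\lambda\bar z},\\
P\sigma(\lambda)=\int\kappa(z,\lambda)\,d\sigma(z),\qquad \kappa(z,\lambda)=\frac{1-|\lambda|^2}{(z-\lambda)(1-\bar\lambda z)}.
\end{gather*}
Then $C\sigma=P\sigma-\overline{G\sigma}$ almost everywhere in $\D$. The function $G\sigma$ is unchanged if $\sigma$ is replaced by its balayage to $\T$, which has a density in $L^1(m)$. Kolmogorov's weak type inequality and the density of trigonometric polynomials therefore give
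\begin{equation}\label{weak}
G\sigma\in H^{1/2},\qquad m(|G\sigma|>s)=o(1/s).
\end{equation}
The function $P(\sigma|\T)$ is the Poisson integral of $\bar\zeta\,d\sigma/dm$. To estimate $P(\sigma|\D)$, write
\[
\langle u\rangle_\delta=\frac1\delta\int_{1-\delta}^1\int_\T|u(r\zeta)|\,dm(\zeta)\,dr,\qquad 0<\delta\leq1/2.
\]
By the Cauchy--Schwarz inequality, $\int_\T|\kappa(z,r\zeta)|\,dm(\zeta)\leq(1-r^2)^{1/2}\,\big|r^2-|z|^2\big|^{-1/2}$. So $\langle\kappa(z,\cdot)\rangle_\delta$ is uniformly bounded, and tends to zero with $\delta$ for each $z\in\D$. Consequently
\begin{equation}\label{interior}
\langle P(\sigma|\D)\rangle_\delta\leq C\|\sigma\|,\qquad \lim_{\delta\to0}\langle P(\sigma|\D)\rangle_\delta=0.
\end{equation}

\begin{prop}\label{criterion}
Assume (F) and (N). Let $K\in M^n$ be such that $\det\wt K$ has only simple zeros, let $f\in M$, and put $\psi=\wt K^{-1}\wt f$. If $\liminf_{\delta\to0}\langle\psi\rangle_\delta<\infty$, then $f\in[K]_*$.
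\end{prop}

\begin{proof}
We use the bilinear pairing $\int g\cdot\theta\,d\mu$. For $t\geq1$, let $\theta_0\in L^{t'}(\mu,\ell^2)$ annihilate the polynomial multiples of all $k_j$ and $k_a^*$, where $t'$ is the conjugate exponent. It suffices to show that $\theta_0$ annihilates $f$.

For $t<1$, choose $V\geq1$ in $L^t(\mu)$ which dominates a positive multiple of each of $|f|$, $|k_j|$, $|k_a^*|$. These functions lie in $L^1(V^{t-1}\mu)$, and by H\"older's inequality convergence in that space implies convergence in $L^t(\mu)$. So the same reduction holds, now with $|\theta_0|\leq V^{t-1}$.

If $\omega\neq0$, choose also a weak-star dense sequence $\theta_1,\theta_2,\ldots$ in the unit ball of the annihilator of $M$. For $\mu$-almost every $\zeta\in\T$, the vectors $\theta_i(\zeta)$, $i\geq1$, separate the points of $\ell^2$. Otherwise some bounded measurable $x\neq0$ on $\T$ would satisfy $x\cdot\theta_i=0$ pointwise for all $i\geq1$, contrary to (N).

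Write $C_ig=C((g\cdot\theta_i)\mu)$, define $P_ig$ and $G_ig$ likewise, and apply these operations entrywise to $K$. Set
\[
H_i=(C_iK)\psi-C_if.
\]
We claim that $H_0$ agrees almost everywhere with an analytic function on $\D$. Away from the zeros of $\det\wt K$, Lemma \ref{coord}(iii) gives
\[
\bar\partial H_0=-\pi\big((K\psi-f)\cdot\theta_0\big)\mu=0
\]
in the sense of distributions. Near a zero $a$ we have $\psi=cv_a/(\lambda-a)+\psi_0$ with $c\in\C$ and $\psi_0$ analytic. Since $\theta_0$ annihilates $k_a^*$, we have $C_0(Kv_a)(\lambda)=(\lambda-a)C_0k_a^*(\lambda)$. Thus near $a$,
\[
H_0=c\,C_0k_a^*+(C_0K)\psi_0-C_0f.
\]
By Lemma \ref{coord}(iii), $f=ck_a^*+K\psi_0$ holds $\mu$-almost everywhere near $a$. So $\bar\partial H_0=0$ there as well, and Weyl's lemma proves the claim.

For $i\geq1$ we have $H_i=0$ almost everywhere, because $f-K\psi(\lambda)\in(z-\lambda)M$. We also have $G_if=0$ for $i\geq1$. Since $G_iK=0$ for all $i\geq0$,
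\begin{equation}\label{identity}
H_i-\overline{G_if}=(P_iK)\psi-P_if,\qquad i\geq0.
\end{equation}

By \eqref{interior}, the hypothesis on $\psi$ and Chebyshev's inequality, there are radii $r_j\to1$ with the following properties. The integrals $\int_\T|\psi(r_j\zeta)|\,dm$ are bounded. The identities above hold almost everywhere on each circle of radius $r_j$. For each $i$ and each $g\in\{f,k_1,\ldots,k_n\}$,
\[
P_ig(r_j\zeta)\to\bar\zeta\,\omega(\zeta)\,g(\zeta)\cdot\theta_i(\zeta)\quad\text{in }L^1(m).
\]
Put $Y_j(\zeta)=K(\zeta)\psi(r_j\zeta)-f(\zeta)$. By \eqref{identity} and the Cauchy--Schwarz inequality,
\begin{equation}\label{limit}
H_i(r_j\zeta)-\overline{G_if(r_j\zeta)}-\bar\zeta\,\omega\,Y_j\cdot\theta_i\to0\quad\text{in }L^{1/2}(m),
\end{equation}
and the last term on the left is bounded in $L^{1/2}(m)$. In particular $H_0\in H^{1/2}$.

Use \eqref{limit} for $i\geq1$ and pass to a subsequence. Then for almost every $\zeta$ with $\omega(\zeta)>0$ we have $Y_j(\zeta)\cdot\theta_i(\zeta)\to0$ for all $i\geq1$. For fixed $\zeta$ the vectors $Y_j(\zeta)$ lie in a space of dimension at most $n+1$, whose points are separated by finitely many $\theta_i(\zeta)$. Hence $\omega Y_j\to0$ almost everywhere.

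Now \eqref{limit} for $i=0$ shows that $H_0=\overline{G_0f}$ on $\T$. By \eqref{weak} and Lemma \ref{unique}, $G_0f$ is constant. Its derivative at the origin is the conjugate of $\int f\cdot\theta_0\,d\mu$, which therefore vanishes.
\end{proof}

By a \textit{family} we mean a sequence $\f=(f_l)$ in $M$ such that $\Phi=(\sum_l|f_l|^2)^{1/2}$ belongs to $L^t(\mu)$. It defines a bounded map $x\mapsto\sum x_lf_l$ from $\ell^2$ to $M$, and hence operators $\wt\f(z):\ell^2\to\C^n$ which depend analytically on $z$. Put
\[
\Gamma(z)=\wt\f(z)\wt\f(z)^*=\sum_l\wt f_l(z)\wt f_l(z)^*.
\]
A change of orthonormal basis in $\ell^2$ affects neither $\Phi$ nor $\Gamma$. A family is \textit{total} if its linear span is dense in $M$. Total families exist by separability, and for them $\Gamma(z)$ is always invertible.

The \textit{random tuple} $K$ of a total family is given by $k_j=\sum_l\xi_{lj}f_l$, $1\leq j\leq n$, where the $\xi_{lj}$ are independent standard complex Gaussians. The inequality
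\begin{equation}\label{khinchin}
\E\Big|\sum_l\xi_{lj}f_l(z)\Big|^q\leq C_q\Phi(z)^q,\qquad q>0,
\end{equation}
applied to the tails shows that the series converge in $t$-th mean in $M$. We have $\wt K(z)=\Gamma(z)^{1/2}\,\Xi(z)$, where for each fixed $z$ the entries of $\Xi(z)$ are independent standard complex Gaussians.

Each row of $\Xi(z)^{-1}$ has length equal to the reciprocal of the distance from one column of $\Xi(z)$ to the span of the others. That distance is the modulus of a standard complex Gaussian. Also, by the Gram--Schmidt process, $|\det\Xi(z)|$ is a product of the lengths of independent standard Gaussian vectors in $\C^1,\ldots,\C^n$. Therefore
\begin{equation}\label{gauss}
\E\|\Xi(z)^{-1}\|+\E|\det\Xi(z)|+\E|\det\Xi(z)|^{-1}\leq C_n.
\end{equation}

\begin{prop}\label{random}
Assume (F) and (N), and let $K$ be the random tuple of a total family. Almost surely, $\det\wt K$ has only simple zeros and $[K]_*=M$.
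\end{prop}

\begin{proof}
Cover $\D$ by countably many disks, on each of which some $n$ of the $\wt f_l$ form an invertible matrix. On such a disk, $\det\wt K$ is a zero-free multiple of $\det(\eta+N(z))$, where $\eta$ is a Gaussian matrix independent of the analytic matrix function $N$. Fix $N$. For almost every $\eta$, the eigenvalues of $\eta+N(z)$ are distinct outside a discrete set of points $z$, and are locally analytic there. If $\det(\eta-cI+N(z))$ has a multiple zero, then $c$ is either an eigenvalue at a point of this discrete set or a critical value of an eigenvalue branch. There are only countably many such $c$. By Fubini's theorem, the matrices $\eta$ which produce a multiple zero form a null set.

Since $|\Gamma^{-1/2}\wt f_l|\leq1$, we have $|\wt K^{-1}\wt f_l|\leq\|\Xi^{-1}\|$. By \eqref{gauss} and Fatou's lemma, $\liminf_{\delta\to0}\langle\|\Xi^{-1}\|\rangle_\delta$ is almost surely finite. Proposition \ref{criterion} then shows that $[K]_*$ contains every $f_l$.
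\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{general} and \ref{subnormal}]
Fix $K$ with $[K]_*=M$, and let $a_1,a_2,\ldots$ be the zeros of $\det\wt K$. For $i\leq j$ choose a polynomial $p_{ij}$ with $p_{ij}(a_l)=\delta_{il}$ for $l\leq j$. Choose $c_l>0$ so small that $(1+\|p_{ij}\|_\infty)\|c_lk^*_{a_l}\|\leq2^{-l}$ whenever $i\leq j<l$, and put $g=\sum_lc_lk^*_{a_l}$.

Modulo $[K]$ we have $pk_a^*\equiv p(a)k_a^*$ for every polynomial $p$. Hence
\[
p_{ij}g\equiv c_ik^*_{a_i}+p_{ij}\sum_{l>j}c_lk^*_{a_l}.
\]
The last term tends to zero as $j$ increases, or eventually vanishes if there are finitely many zeros. So $[K,g]$ contains each $k^*_{a_i}$, and equals $M$.
\end{proof}

\section{Families of bounded curvature}\label{curvsec}

From now on $M$ is as in Theorem \ref{main} and $\mu=\rho\,dA$, unless stated otherwise. For a total family, $\log\det\Gamma$ is smooth, and it is subharmonic by the Cauchy--Binet formula. Its Laplacian, the \textit{curvature}, governs the expected density of the zeros of $\det\wt K$. We shall enlarge a given family so that this density becomes bounded at the hyperbolic scale.

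Let $D(a,r)=\{z:d(a,z)<r\}$ and $d\tau=(1-|z|^2)^{-2}dA$. The Berezin transform is
\[
Bu(z)=\int_\D u\circ\varphi_z\,dA=\int_\D u(w)\big(1-d(z,w)^2\big)^2d\tau(w).
\]
A slowly varying function $W$ satisfies $W(z)\leq CW(w)(1-d(z,w)^2)^{-N}$ for some $N$, by chaining. Hence
\begin{equation}\label{slow}
|B\log W-\log W|\leq C.
\end{equation}
For a positive measure $\nu$ on $\D$ put
\[
U_\nu(z)=\int\gamma(d(z,w))\,d\nu(w),\qquad\gamma(r)=\log\frac1r-\frac{1-r^2}2.
\]
Note that $\gamma(r)\geq(1-r)^2$, and that the two are comparable near $r=1$. The $\tau$-average of $\gamma(d(\cdot,w))$ over $D(z,1/2)$ is thus at most $C(1-d(z,w)^2)^2$. This kernel is slowly varying and has $\tau$-integral one. It follows that the averages of $U_\nu$ over the disks $D(z,1/2)$ are at most $C\sup_a\nu(D(a,1/8))$, and then that
\begin{equation}\label{potential}
BU_\nu\leq C\sup_a\nu(D(a,1/8)).
\end{equation}

\begin{lemma}\label{majorant}
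Let $\Phi\in L^t(\rho\,dA)$ be the norm of a non-zero analytic function with values in a Hilbert space. Then there is a slowly varying $W\geq\Phi$ with $\|W\|\leq C\|\Phi\|$. All constants depend only on $t$ and $\rho$.
\end{lemma}

\begin{proof}
Let $N$ be an exponent as above for the slowly varying function $\rho(z)(1-|z|^2)^2$, and put $W(z)^t=C\int\Phi(w)^t(1-d(z,w)^2)^{N+2}d\tau(w)$. Fubini's theorem gives the norm bound. Subharmonicity of $\Phi^t$ gives $W\geq\Phi$ for suitable $C$, and the kernel is slowly varying in $z$, uniformly in $w$.
\end{proof}

\begin{prop}\label{curvature}
Let $\f_0$ be a total family with $\Phi_0\leq W$, where $W\in L^t(\mu)$ is slowly varying. Then $\f_0$ is part of a family with $\Phi^2\leq2W^2$ for which the Riesz measure $\nu$ of $\frac12\log\det\Gamma$ satisfies
\[
\sup_a\nu(D(a,1/8))\leq C.
\]
The constant depends only on $n$ and on the constant of slow variation of $W$.
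\end{prop}

Let $\X$ be the set of matrix functions $\Gamma_0+\Gamma_1$, where $\Gamma_0$ comes from $\f_0$ and $\Gamma_1$ from an arbitrary family with $\Phi_1\leq W$. The proof is a fixed point argument in $\X$, and needs two lemmas.

\begin{lemma}\label{compact}
The set $\X$ is convex, and compact for locally uniform convergence.
\end{lemma}

\begin{proof}
Convexity follows by scaling and concatenating families. Consider a family with $\Phi\leq W$. The vectors $x\in\ell^2$ for which $\wt\f x$ vanishes to order $j$ at the origin form a subspace of codimension at most $nj$. After a change of basis, and after discarding or adding zero functions, we may therefore assume that $\wt f_l$ vanishes to order $\lfloor(l-1)/n\rfloor$. By the Schwarz lemma,
\[
|\wt f_l(z)|\leq C_r(|z|/r)^{\lfloor(l-1)/n\rfloor},\qquad|z|\leq r<1,
\]
with $C_r$ independent of the family. Given a sequence of such families, pass to a subsequence along which each $\wt f_l$ converges locally uniformly. By Lemma \ref{coord}(iii) and dominated convergence, each $f_l$ converges in $M$. The limit family has $\Phi\leq W$, and the displayed bound gives convergence of the matrices $\Gamma$.
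\end{proof}

Let $(z_q)$ be a maximal $1/8$-separated sequence for the metric $d$. Fix a smooth $\chi\geq0$ which equals $1$ on $D(0,1/8)$ and has compact support in $D(0,1/4)$. Put $Q_q=D(z_q,1/2)$ and
\[
m_q(\Gamma)=\int(\chi\circ\varphi_{z_q})\,\Delta\log\det\Gamma\,dA,\qquad
J_q(\Gamma,\Gamma')=\frac1{\tau(Q_q)}\int_{Q_q}\Tr(\Gamma^{-1}\Gamma')\,d\tau.
\]
Both are continuous in $\Gamma\in\X$, because $\Gamma\geq\Gamma_0>0$; for $m_q$, integrate by parts. Moreover $J_q$ is linear in $\Gamma'$, and $J_q(\Gamma,\Gamma)=n$.

\begin{lemma}\label{improve}
There is a constant $\Lambda$, depending only on $n$ and the constant of slow variation of $W$, with the following property. For each $\Gamma\in\X$ and each $q_0$, there is $\Gamma^\sharp\in\X$ such that for every $q\leq q_0$,
\begin{equation}\label{alternative}
m_q(\Gamma)<\Lambda\qquad\text{or}\qquad J_q(\Gamma,\Gamma^\sharp)>n.
\end{equation}
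\end{lemma}

\begin{proof}
We first describe an operation on families with invertible $\Gamma$. Let $\Pi_z=\wt\f(z)^*\Gamma(z)^{-1}\wt\f(z)$, an orthogonal projection of rank $n$ in $\ell^2$. Given $a\in\D$, choose an orthonormal basis whose first $n$ vectors span the range of $\Pi_a$. Then $f_l\in(z-a)M$ for $l>n$. To \textit{split at $a$} is to replace each $f_l$ with $l>n$ by the two elements
\[
\varphi_af_l/\sqrt2,\qquad f_l/(\sqrt2\,\varphi_a)
\]
of $M$. Let $c(r)=(r^2+r^{-2})/2$. Splitting multiplies $\Phi(z)^2$ by at most $c(d(a,z))$, and it adds to $\Gamma(z)$ the positive semidefinite matrix
\[
\big(c(d(a,z))-1\big)\Gamma_a(z),\qquad\Gamma_a=\wt\f(I-\Pi_a)\wt\f^{\,*}.
\]
With $\|\cdot\|_2$ the Hilbert--Schmidt norm, we have
\begin{equation}\label{trace}
\Tr\big(\Gamma(z)^{-1}\Gamma_a(z)\big)=\Tr\big(\Pi_z(I-\Pi_a)\big)=\tfrac12\|\Pi_z-\Pi_a\|_2^2.
\end{equation}

The point of the operation is that $c(r)-1=(1-r^2)^2/(2r^2)$ vanishes to second order at $r=1$, so that $\log c\leq C\gamma$. Start from a family with $\Phi^2\leq2W^2$, and split successively at finitely many points, at most one chosen from each $Q_q$. The logarithm of any partial sum of the resulting series $\Phi^2$ is subharmonic, and so is at most its Berezin transform. By \eqref{slow} and \eqref{potential}, the result satisfies
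\begin{equation}\label{cost}
\Phi\leq C_0W,
\end{equation}
with $C_0$ independent of the points. Fix $\eta\in(0,1/4)$ so that $\frac1{64}\log\frac1{4\eta}>nC_0^2$.

Now start from a family representing the given $\Gamma$, and treat $q=1,\ldots,q_0$ in turn. Let $\Gamma'\geq\Gamma$ be the current matrix, and let $\wt\f$ and $\Pi_z$ refer to the current family.

\textit{Case 1: there are $a\in D(z_q,1/4)$ and $b\in D(a,\eta)$ with $\|\Pi_a-\Pi_b\|_2>1$.} Both points lie in $Q_q$. For every $z$, the two quantities \eqref{trace} for $a$ and $b$ have sum at least $1/4$. If $\eta<d(a,z)<1/4$, then $z\in Q_q$ and $d(b,z)\leq2d(a,z)$. So both $c(d(a,z))-1$ and $c(d(b,z))-1$ are at least $1/(16\,d(a,z)^2)$. Integrating over this annulus, we find that splitting at one of the two points gives a matrix $\Gamma''$ with
\[
J_q(\Gamma,\Gamma'')\geq J_q(\Gamma',\Gamma'')\geq\frac1{64}\log\frac1{4\eta}>nC_0^2.
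\]
We split at that point.

\textit{Case 2: there is no such pair.} We leave the family unchanged.

Let $\Gamma^+$ be the final matrix. By \eqref{cost}, $\Gamma^\sharp=\Gamma_0+C_0^{-2}\Gamma^+$ belongs to $\X$. Suppose that $J_q(\Gamma,\Gamma^\sharp)\leq n$ for some $q\leq q_0$. The matrices only increase, so Case 2 occurred at step $q$, and the matrix $\Gamma'$ of that step satisfies $J_q(\Gamma,\Gamma')\leq nC_0^2$.

Let $a\in D(z_q,1/4)$. For the family of step $q$, \eqref{trace} gives
\[
\tfrac12\Gamma'\leq\wt\f\,\Pi_a\wt\f^{\,*}\leq\Gamma'\qquad\text{on }D(a,\eta).
\]
The middle matrix equals $TT^*$ for an analytic $n\times n$ matrix $T$. So the logarithm $h$ of its determinant is harmonic on $D(a,\eta)$, and there
\[
-\Tr(\Gamma^{-1}\Gamma')\leq-\log\det(\Gamma^{-1}\Gamma')\leq\log\det\Gamma-h\leq n\log2.
\]
Thus $\log\det\Gamma-h$ has bounded norm in $L^1(D(a,\eta),\tau)$. Testing against a cutoff function shows that $\Delta\log\det\Gamma$ has bounded mass on $D(a,\eta/2)$. A bounded number of these disks cover $D(z_q,1/4)$. Hence $m_q(\Gamma)<\Lambda$, with $\Lambda$ depending only on $n$ and $C_0$.
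\end{proof}

\begin{proof}[Proof of Proposition \ref{curvature}]
Fix $q_0$. For fixed $\Gamma^\sharp$, the condition that \eqref{alternative} holds for all $q\leq q_0$ is open in $\Gamma$. By the two lemmas, $\X$ is covered by finitely many such open sets, corresponding to matrices $\Gamma_i^\sharp$. Let $(\beta_i)$ be a subordinate partition of unity. By Brouwer's theorem on the convex hull of the $\Gamma_i^\sharp$, there is $\Gamma\in\X$ with
\[
\Gamma=\sum_i\beta_i(\Gamma)\,\Gamma_i^\sharp.
\]
Suppose that $m_q(\Gamma)\geq\Lambda$ for some $q\leq q_0$. Then $J_q(\Gamma,\Gamma_i^\sharp)>n$ whenever $\beta_i(\Gamma)>0$, and linearity gives the contradiction $J_q(\Gamma,\Gamma)>n$. So $m_q(\Gamma)<\Lambda$ for all $q\leq q_0$.

By compactness, some $\Gamma\in\X$ satisfies $m_q(\Gamma)\leq\Lambda$ for all $q$. Each disk $D(a,1/8)$ is covered by boundedly many of the disks $D(z_q,1/8)$, and the proposition follows.
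\end{proof}

\section{Division by non-commuting Horowitz factors}\label{divsec}

Let $b_a=(|a|/a)\varphi_a$, with $b_0=z$. The Horowitz factor \cite{Ho} is $h_a=b_a(2-b_a)$. Its only zero in $\D$ is a simple one at $a$. We have $|h_a|\leq3$, $0\leq h_a(0)\leq1$, and $|h_a|\geq1$ on $\T$. Moreover
\begin{equation}\label{factor}
|1-h_a(z)|=|1-b_a(z)|^2\leq\frac{4(1-|a|)^2}{(1-|z|)^2},\qquad|h_a(z)|\geq e^{-\gamma(d(a,z))}.
\end{equation}
The second estimate follows from $\log(2-r)\geq(1-r^2)/2$. The function $\gamma$ also appears in Jensen's formula. If $u$ is subharmonic with Riesz measure $\nu$, then
\[
\int_\T u(\varphi_z(r\zeta))\,dm(\zeta)-u(z)=\int\log^+\frac r{d(z,w)}\,d\nu(w),
\]
and integration against $2r\,dr$ gives $Bu-u=U_\nu$. In the scalar case this is the mechanism behind Horowitz's theorem; see also \cite{Lu} and \cite[Chapter 4]{HKZ}.

Let $L\in M^n$, let $a$ be a simple zero of $\det\wt L$, and let $v$ be a unit vector in $\ker\wt L(a)$. To \textit{remove the zero $a$} is to replace $L$ by $LE^{-1}$, where
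\[
E(z)=I+(h_a(z)-1)vv^*.
\]
The new tuple lies in $M^n$, because $Lv\in(z-a)M$. The determinant is divided by $h_a$. Also $\|E(z)\|\leq3$, $\|E(0)\|\leq1$ and $\|E(z)^{-1}\|\leq e^{\gamma(d(a,z))}$. A \textit{reduction} of $K$ is a tuple obtained from $K$ by removing finitely many zeros, one after another, in any order.

The next lemma uses the normalized Gaussian determinant as in the Offord-type estimates of Sodin \cite{So}.

\begin{lemma}\label{domination}
Let $K$ be the random tuple of the family in Proposition \ref{curvature}. There is a random function $W_K$ with $\E\,W_K(z)^t\leq CW(z)^t$ such that, almost surely, every reduction $L$ of $K$ satisfies $|L|\leq W_K$ almost everywhere. Moreover, the zeros of $\det\wt K$ almost surely satisfy $\sum_a(1-|a|)^2<\infty$.
\end{lemma}

\begin{proof}
Put
\[
x=\log(1+|K|/W),\qquad y=\log|\det\Xi|=\log|\det\wt K|-\tfrac12\log\det\Gamma.
\]
By \eqref{khinchin} and \eqref{gauss}, we have $\E e^{qx(z)}\leq C_{q,n}$ for all $q>0$, and $\E e^{|y(z)|}\leq C_n$. In particular, almost surely, all the functions $B^jx$ and $B^j|y|$ are finite almost everywhere.

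Subtract Jensen's formulas for the two terms of $y$, and then integrate in $r$. With $\nu$ as in Proposition \ref{curvature}, this gives
\[
\sum_a\gamma(d(a,z))=U_\nu(z)+By(z)-y(z)
\]
for almost every $z$. The right side is finite almost everywhere, which proves the last assertion. It also follows that every reduction satisfies
\[
\log|L|\leq\log W+x+U_\nu+By-y.
\]

Since $\log|L|$ is subharmonic, $\log|L|\leq B^j\log|L|$ for every $j$. Fix an integer $J\geq3t$, apply $B^j$, and average over $j=1,\ldots,J$. The terms containing $y$ telescope. By \eqref{slow} and \eqref{potential} we obtain
\[
\log|L|\leq\log W+C+\frac1J\sum_{j=1}^JB^jx+\frac1JB^{J+1}y-\frac1JBy=:\log W_K.
\]
At a fixed point, each $B^j$ is integration against a probability measure. By Jensen's inequality and $3t/J\leq1$, the exponentials of the last three terms have bounded moments of order $3t$. H\"older's inequality completes the proof.
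\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g=(g_1,\ldots,g_n)$. Extend it to a total family $\f_0$ with $\|\Phi_0\|\leq2\|g\|$, and apply Lemma \ref{majorant} and Proposition \ref{curvature}. By Chebyshev's inequality, we can fix a realization $K$ of the random tuple for which the conclusions of Proposition \ref{random} and Lemma \ref{domination} hold, and
\[
\|W_K\|\leq C\|g\|,\qquad\|\Xi(0)^{-1}\|\leq C.
\]
All constants depend only on $n$, $t$ and $\rho$.

We shall construct $F\in M^n$ such that $|F|\leq W_K$, $\det\wt F$ has no zeros, $[K]\subset[F]$, and $\wt K(0)=\wt F(0)T$ for a contractive matrix $T$. If $\det\wt K$ has finitely many zeros, we obtain $F$ by removing them all. So assume that the zeros form an infinite sequence $a_1,a_2,\ldots$

For each $\varepsilon>0$ there is $p(\varepsilon)$ with the following property: if $L$ is \textit{any} reduction of $K$, and $L'$ is obtained from $L$ by removing finitely many zeros $a_l$ with $l>p(\varepsilon)$, then
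\begin{equation}\label{far}
\|L'-L\|\leq\varepsilon.
\end{equation}
Indeed, $|L'-L|\leq2W_K$, which controls the integral over $|z|>r$ when $r$ is close to one. On $|z|\leq r$, for $p$ large, \eqref{factor} gives
\[
|L'-L|\leq W_K\Big(\exp\Big(C_r\sum_{l>p}(1-|a_l|)^2\Big)-1\Big).
\]

Choose $0=p_0<p_1<\cdots$ with $p_{j+1}\geq p(4^{-p_j})$, and let $Z_j=\{a_l:p_{j-1}<l\leq p_j\}$. Remove these blocks in the order
\[
Z_1,\quad Z_3,\ Z_2,\quad Z_5,\ Z_4,\quad Z_7,\ Z_6,\quad\ldots
\]
For odd $j$, let $L_j$ be the tuple reached when $Z_1\cup\dots\cup Z_j$ has been removed. Let $L_j'$ be the tuple reached when the next block $Z_{j+2}$ has been removed as well. By \eqref{far}, the $L_j$ converge to some $F\in M^n$, and
\[
\|L_j'-L_j\|\leq4^{-p_j},\qquad\|F-L_{j+2}\|\leq4^{-p_{j+1}}.
\]
We have $|F|\leq W_K$, and $\det\wt F=\det\wt K/\prod_lh_{a_l}$ has no zeros.

Multiplying the removed factors back, we get $K=L_jT_j$ and $L_j'=L_{j+2}T_j'$. Here $T_j$ and $T_j'$ are analytic matrix functions with $\|T_j\|_\infty\leq3^{p_j}$ and $\|T_j'\|_\infty\leq3^{p_{j+1}-p_j}$. In the identity
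\[
K-FT_j'T_j=(L_j-L_j')T_j+(L_{j+2}-F)T_j'T_j,
\]
the two terms on the right have norms at most $(3/4)^{p_j}$ and $(3/4)^{p_{j+1}}$. Thus $[K]\subset[F]$. Each $T_j(0)$ is a contraction, and we take for $T$ a limit point of these matrices. This completes the construction.

By Lemma \ref{division}, $[F]\supset[K]_*=M$. Finally, the matrix $R=\wt K(0)^{-1}\wt g(0)$ satisfies $\|R\|\leq\|\Xi(0)^{-1}\|$, because $\wt g\,\wt g^{\,*}\leq\Gamma$. The tuple $FTR$ has coordinates $\wt g(0)$ at the origin, so it is congruent to $g$ modulo $zM$, and $TR$ is invertible. Hence $FTR$ generates $M$, and $\|FTR\|\leq C\|g\|$.
\end{proof}

\begin{proof}[Proof of the positive statements in Corollary \ref{boundary}]
A non-zero invariant subspace $M$ has index one by \cite{ARS09}, so Theorem \ref{general} gives two generators.

Suppose that $\mu|\D=\rho\,dA$. By Proposition \ref{random}, $M=[k]_*$ for some $k$. The zeros $a_l$ of $\wt k$ are zeros of $k$, so $\sum_l\gamma(d(a_l,\cdot))\leq B\log|k|-\log|k|$. Let $W$ be the majorant of $|k|$ from Lemma \ref{majorant}. By \eqref{slow}, $B\log|k|\leq\log W+C$, and in particular $\sum_l(1-|a_l|)^2<\infty$. By \eqref{factor}, each quotient of $k$ by a finite product of distinct factors $h_{a_l}$ is bounded by $CW$ on $\D$ and by $|k|$ on $\T$.

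The elements of $M$ which satisfy these two bounds form a weakly compact set. On this set, pointwise convergence in $\D$ implies weak convergence, since elements are determined by their values in $\D$. Hence $F=k/\prod_lh_{a_l}$ lies in this set, and so do the functions $Fh_{a_1}\cdots h_{a_j}=k/\prod_{l>j}h_{a_l}$. The latter converge weakly to $k$, so $k\in[F]$. As $\wt F$ has no zeros, Lemma \ref{division} gives $[F]=M$.
\end{proof}

\section{Invariant subspaces which need an extra generator}\label{examplesec}

It remains to prove the sharpness statements.

\begin{prop}\label{example}
Let $1\leq t<\infty$ and $n\geq1$. There is a space of analytic functions $\Po^t(\mu)$ with $\mu(\T)>0$, and an invariant subspace $M$ of index one, such that the direct sum of $n$ copies of $M$ is not generated by $n$ elements.
\end{prop}

\begin{proof}
Let $s(z)=(1+z)/2$ and $r_j=1-2^{-j-1}$. We shall choose integers $N_j$ with $(r_{j-1}/r_j)^{N_j}\leq2^{-j}$. Put
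\[
h=\prod_{j\geq1}\big(1-(s/r_j)^{N_j}\big),\qquad V=\prod_{j\geq1}\big(1+(|s|/r_j)^{N_j}\big),\qquad\mu=V^{-t}dA+\sigma,
\]
where $\sigma$ is harmonic measure for the left half of $\D$ at the point $-1/2$. Then $\mu(\T)>0$. Evaluations are locally uniformly bounded, because $V$ is locally bounded. If polynomials converge in $L^t(\mu)$ and tend to zero in $\D$, then they tend to zero in the Hardy space of the half-disk, and thus in $L^t(\sigma)$. So $\Po^t(\mu)$ is a space of analytic functions. It contains $h$, since the partial products are polynomials dominated by $V\in L^t(\mu)$.

Let $Z$ be the set of zeros of $h$ in the open upper half of $\D$, and let $M$ consist of the functions in $\Po^t(\mu)$ which vanish on $Z$. It has index one. The zeros of $h$ are simple, and any one of them can be divided out. So the common zeros of $M$ are exactly the points of $Z$, and they are simple.

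Suppose that the columns of an $n\times n$ matrix $F$ generate the direct sum. Then $F(a)$ is invertible for $a\notin Z$, while $F(a)=0$ and $F'(a)$ is invertible for $a\in Z$. Thus $\Theta=\det F$ vanishes exactly on $Z$, with multiplicity $n$. By Hadamard's inequality we may normalize so that $\int|\Theta|^{t/n}V^{-t}dA\leq1$.

On $\Omega_j=\{z\in\D:|s(z)|<r_{j+1}\}$ we have $V\leq C_j(1+(|s|/r_j)^{N_j})$, where $C_j$ depends only on $N_1,\ldots,N_{j-1}$. So for all large $j$, and with $N=N_j$,
\begin{equation}\label{impossible}
|\Theta(0)|\geq1/j,\qquad\int_{\Omega_j}|\Theta|^{t/n}\big(1+(|s|/r_j)^N\big)^{-t}dA\leq C_j^t.
\end{equation}
The set $Z\cap\Omega_j$ depends only on $N_1,\ldots,N_j$. It therefore suffices to prove the following claim, and to choose the $N_j$ inductively: given $N_1,\ldots,N_{j-1}$, if $N_j=N$ is large enough, then no analytic function on $\Omega_j$ with zero set $Z\cap\Omega_j$, of multiplicity $n$, satisfies \eqref{impossible}.

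Suppose that such functions $\Theta_N$ exist for arbitrarily large $N$. The subharmonic functions $u_N=(nN)^{-1}\log|\Theta_N|$ are locally bounded above by \eqref{impossible}, and $\liminf u_N(0)\geq0$. By the compactness theorem for subharmonic functions, a subsequence converges in $L^1_{\mathrm{loc}}(\Omega_j)$ to a subharmonic $u$ with
\[
u(0)\geq0,\qquad u\leq\log^+(|s|/r_j).
\]
By the maximum principle, $u=0$ on the convex set $\{z\in\D:|s|<r_j\}$. The Riesz measure of $u$ is the limit of the normalized counting measures of the zeros. It is thus a positive multiple of arc length on $\{z\in\D:|s|=r_j,\ \operatorname{Im}z\geq0\}$. The complement of this arc in $\Omega_j$ is connected, and $u$ is harmonic there. So $u=0$ almost everywhere, which is impossible since its Riesz measure is non-zero.
\end{proof}

The case $n=1$ completes the proof of Corollary \ref{boundary}. For $t=2$, the shift on the direct sum in Proposition \ref{example} satisfies the hypotheses of Theorem \ref{subnormal} and has multiplicity $n+1$. The shift on $n$ copies of $H^2$ has multiplicity $n$. This completes the proof of Theorem \ref{subnormal}.

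\end{document}
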